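\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\B}{\mathbb B}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gc}{\mathfrak c}
\newcommand{\rest}{{\restriction}}
\newcommand{\bv}[1]{[\![#1]\!]}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\nor}{nor}
\DeclareMathOperator{\forb}{forb}
\DeclareMathOperator{\bg}{beg}
\DeclareMathOperator{\en}{end}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rng}{rng}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{fact}[theorem]{Fact}
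\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\title[Bounding ccc forcing with large continuum]{Norms on possibilities and $\omega^\omega$-bounding ccc forcing with large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Creatures whose norms survive cutting are used to form well-ordered products of Maharam submeasures. The resulting ccc forcing makes $\cov(\N)=\non(\N)$ any prescribed regular uncountable cardinal and does not change $\gb$ or $\gd$. It also yields Maharam algebras of arbitrarily large exhaustivity rank.
\end{abstract}

\maketitle

\section{Introduction}

We apply norms resembling those of Ros{\l}anowski and Shelah \cite{RS97} to Cicho\'n's diagram. Every assignment of $\aleph_1$ and $\aleph_2$ to the diagram that obeys the known restrictions is consistent \cite[Chapter 7]{BJ95}. Much less is known about larger values when $\cov(\M)<\non(\M)$; see \cite[1.1]{FGKS17}, \cite[Question 3]{GKMS22} and \cite{Br23}. We deal with the following two cases of this problem.

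\begin{problem}\label{prob}
Let $\theta<\theta'$ be regular uncountable cardinals. Is it consistent that
\begin{enumerate}
\item[(A)] $\cov(\N)=\non(\N)=\theta$ and $\gb=\theta'$?
\item[(B)] $\gd=\theta$ and $\cov(\N)=\non(\N)=\theta'$?
\end{enumerate}
\end{problem}

Both answers are positive. In fact, over any ground model and for any regular uncountable $\mu$, there is a ccc $\omega^\omega$-bounding forcing which gives $\cov(\N)=\non(\N)=\mu$. We compute the whole diagram in the extension (\ref{main}). The forcing comes from a product theorem for submeasures (\ref{product}), whose proof is purely combinatorial. The following notions are needed to state it.

\begin{definition}\label{basic}\
\begin{enumerate}
\item A \emph{submeasure} on a Boolean algebra is a monotone subadditive real function $\nu$ with $\nu(0)=0$. It is \emph{normalized} if $\nu(1)=1$, and \emph{exhaustive} if $\nu(a_n)\to0$ for every disjoint sequence $\langle a_n:n<\omega\rangle$.
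\item A \emph{Maharam algebra} is a complete Boolean algebra with a strictly positive submeasure that is continuous along monotone sequences.
\item Let $\nu$ be exhaustive and $\varepsilon>0$. The finite disjoint families of elements of submeasure $\geq\varepsilon$ are well founded under reverse inclusion, and $\rk_\varepsilon(\nu)$ is the rank of the empty family. The \emph{exhaustivity rank} of $\nu$ is $\sup_{\varepsilon>0}\rk_\varepsilon(\nu)$. It is an invariant of a Maharam algebra (see \cite{PV18}).
\end{enumerate}
\end{definition}

For $\theta=\aleph_1$ and $\theta'=\aleph_2$, countable support iterations solve \ref{prob}; for example, (A) holds in the Laver model. To our knowledge no other instance was known, and the existing methods do not seem to apply. Both (A) and (B) imply $\cov(\M)<\non(\M)$, whereas finite support iterations of limit length force $\non(\M)\leq\cov(\M)$. Adding random reals at the end gives $\gb\leq\cov(\N)$ and $\non(\N)\leq\gd$. The same two inequalities hold in Brendle's shattered models \cite{Br23}, where $\aleph_1<\cov(\M)=\non(\N)<\cov(\N)=\non(\M)$. The creature models of Fischer, Goldstern, Kellner and Shelah \cite{FGKS17}, and those of Goldstern and Klausner \cite{GK21}, have large continuum but satisfy $\gd=\cov(\N)=\aleph_1$.

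The product theorem has a second use. Talagrand \cite{Ta08} found the first Maharam algebra which is not a measure algebra, and Fremlin \cite[539Z]{Fr} asked about the possible size of the rank. Perovi\'c and Veli\v{c}kovi\'c \cite{PV18} showed that the ranks are unbounded in $\omega_1$. We show that they are unbounded in the ordinals (\ref{rank}).

As in \cite{RS97}, we give a constraint a logarithmic norm, so that it can be cut into pieces with little loss of norm. Several constraints can then be met on separate sets of coordinates. There the coordinates are allotted by Hall's theorem. Ours are well ordered and are allotted by a greedy rule, a relative of the selection lemma of Roberts \cite{Ro93}.

We owe much to the solution of Maharam's problem. Thin sets are due to Roberts, and thin sets with large holes to Farah \cite{Fa04}. The downward recursion, the ultrafilter limit and the use of weights that are small negative powers of a length follow Talagrand \cite{Ta08}. For products of finitely many submeasures see \cite[\S392]{Fr}. The new ingredient is that a creature is paid for only on a set, its \emph{guard}, which is determined before the creature begins. This lets us glue covers of sections at no cost, and that in turn carries exhaustivity through limit ordinals.

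We use the inequalities of Cicho\'n's diagram and two standard facts. A \emph{slalom} is a sequence $S$ of subsets of $\omega$ with $|S(n)|\leq2^n$. It \emph{catches} $f\in\omega^\omega$ if $f(n)\in S(n)$ for almost all $n$.

\begin{fact}[see {\cite[\S393]{Fr}}]\label{completion}
Let $\nu$ be a non-zero exhaustive submeasure on $\A$. The completion of $\A$ in the pseudometric $\nu(a\triangle b)$, with the continuous extension of $\nu$, is a Maharam algebra. Maharam algebras are ccc and $\omega^\omega$-bounding, and their metrically closed subalgebras are complete subalgebras.
\end{fact}

\begin{fact}[Bartoszy\'nski, Miller; see {\cite[\S\S2.3, 2.4]{BJ95}}]\label{char}\
\begin{enumerate}
\item $\add(\N)$ is the least size of a subset of $\omega^\omega$ not caught by a single slalom. $\cof(\N)$ is the least number of slaloms needed to catch all of $\omega^\omega$.
\item $\cov(\M)$ is the least size of $F\subseteq\omega^\omega$ such that no function agrees infinitely often with every member of $F$. $\non(\M)$ is the least size of $F\subseteq\omega^\omega$ such that every function agrees infinitely often with some member of $F$.
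\end{enumerate}
\end{fact}

\noindent\textbf{Basic notation.} Throughout, $\kappa$ is an ordinal. For $\xi<\kappa$, $K_\xi$ is a compact zero-dimensional Hausdorff space and $\varphi_\xi$ is a normalized exhaustive submeasure on its clopen sets. For $\alpha\leq\kappa$ let $K^\alpha=\prod_{\alpha\leq\xi<\kappa}K_\xi$, so $K^\kappa$ is a singleton, and let $K=K^0$.

A \emph{node} (over $\alpha$) of \emph{height} $\beta\in[\alpha,\kappa]$ is an element $s$ of $\prod_{\alpha\leq\xi<\beta}K_\xi$. The \emph{section} of $Y\subseteq K^\alpha$ at $s$ is $Y_s=\{z\in K^\beta:s^\frown z\in Y\}$. If $Y$ is clopen, then $s\mapsto Y_s$ is locally constant, so it takes finitely many values at each height. The set $Y$ is \emph{determined below $\beta$} if membership of $x$ in $Y$ depends only on $x\rest\beta$. In that case ``$s\in Y$'' makes sense for nodes of height at least $\beta$. For $k\geq1$ put
\[c_k=1-2^{-k},\qquad a_k=2^{-2k-3},\qquad \rho_k=4^{a_k}.\]

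\section{Guarded creatures}

We first define approximations $\nu^\alpha_{k,p}$ to the product submeasure. The parameter $p\geq1$ stays fixed until Section 3.

\begin{definition}\label{creature}
By downward recursion on $k=p,\dots,1$, and for all $\alpha\leq\kappa$ at once, we define classes $\K^\alpha_{k,p}$ and functions $\nu^\alpha_{k,p}$ on the clopen subsets of $K^\alpha$.
\begin{enumerate}
\item A \emph{creature} $t$ over $\alpha$ consists of ordinals $\alpha\leq m_0<\dots<m_N\leq\kappa$ (with $N\geq1$) and clopen sets $C_t,X_0,\dots,X_{N-1}\subseteq K^\alpha$. The \emph{guard} $C_t$ is determined below $m_0$, and $X_i$ is determined below $m_{i+1}$. The intervals $[m_i,m_{i+1})$ are the \emph{rounds} of $t$. We put
\[\bg(t)=m_0,\qquad \en(t)=m_N,\qquad \forb(t)=C_t\cap\bigcap_{i<N}X_i.\]
Each creature is labelled as being of one of the two kinds below.
\item A \emph{simple} creature has $N=1$, $m_1=m_0+1$ and $X_0=\{x:x(m_0)\in a\}$ for a clopen $a\subseteq K_{m_0}$. Its \emph{weight} is $w(t)=\varphi_{m_0}(a)$.
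\item A creature \emph{of order $j$}, where $1\leq j<p$, satisfies
\[\nu^{m_i}_{j+1,p}\big(K^{m_i}\setminus(X_i)_s\big)>2^{-j}\]
for all $i<N$ and all nodes $s$ of height $m_i$. Its \emph{norm} and \emph{weight} are
\[\nor(t)=\min\{j,\ a_j\log_2(N/2^{j+2})\},\qquad w(t)=2^{-\nor(t)}.\]
\item $\K^\alpha_{k,p}$ consists of the creatures over $\alpha$ which are simple or of some order $j$ with $k\leq j<p$.
\item The \emph{price} of a finite family $\cP$ of creatures over $\alpha$ (repetitions allowed) is
\[\|\cP\|=\max_{x\in K^\alpha}\sum\{w(t):t\in\cP,\ x\in C_t\}.\]
We say that $\cP$ \emph{covers} $Y$ if $Y\subseteq\bigcup_{t\in\cP}\forb(t)$. Finally,
\[\nu^\alpha_{k,p}(Y)=\min\big\{1,\ \inf\{\|\cP\|:\cP\subseteq\K^\alpha_{k,p}\text{ covers }Y\}\big\}.\]
\end{enumerate}
\end{definition}

\begin{remark}\label{easy}\
\begin{enumerate}
\item Each $\nu^\alpha_{k,p}$ is a submeasure, and $\nu^\alpha_{k,p}\leq\nu^\alpha_{k+1,p}$. There are no creatures over $\kappa$, so $\nu^\kappa_{k,p}(K^\kappa)=1$.
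\item Creatures with empty guard will always be dropped. Hence all members of a family of price $<1$ have weight $<1$. A creature of order $j$ has weight at least $2^{-j}$. If its weight is $<1$, then it has more than $2^{j+2}\geq8$ rounds.
\item Let $t$ be a creature over $\alpha$ and $s$ a node of height $\delta\leq\bg(t)$. Taking sections at $s$ gives a creature $t_s$ over $\delta$, of the same kind and weight. Conversely, a creature over $\delta$ is a creature over $\alpha$ once its sets are viewed as cylinders. A guard may always be shrunk to a clopen subset determined below $\bg(t)$.
\end{enumerate}
\end{remark}

The next statement resembles the cutting property of \cite[\S2]{RS97}.

\begin{proposition}\label{cut}
Each $t\in\K^\alpha_{k,p}$ with $w(t)<1$ has \emph{pieces} $t^1,t^2,t^3\in\K^\alpha_{k,p}$, all with guard $C_t$, such that
\begin{enumerate}
\item[(a)] $\forb(t)\subseteq\forb(t^\ell)$ and $w(t^\ell)\leq\rho_kw(t)$;
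\item[(b)] $\bg(t^1)=\bg(t)$ and $\en(t^1)\leq\en(t^2)$;
\item[(c)] for $\ell=1,2$ and every ordinal $\delta$, either $\en(t^\ell)\leq\delta$ or $\bg(t^{\ell+1})\geq\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $t$ is simple, let $t^\ell=t$. Otherwise let $t$ have order $j$ and $N$ rounds, and put $n=\lfloor N/3\rfloor$. As $N>8$, we have $n\geq N/4$. Let $t^\ell$ be the creature of order $j$ formed by the rounds, and the sets $X_i$, with $(\ell-1)n\leq i<\ell n$. Then $\nor(t^\ell)\geq\nor(t)-2a_j\geq\nor(t)-2a_k$, and $\en(t^\ell)=\bg(t^{\ell+1})$ for $\ell=1,2$.
\end{proof}

\section{Getting a non-zero submeasure}

We must show that a family of small price cannot cover the space. The first step says that we may head for a large set $H$ while keeping the sections of a given set $Y$ small. Either we reach $H$, or the section of $Y$ becomes cheaper by a definite amount.

\begin{proposition}\label{pass}
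Let $k\leq p$. Write $\nu^\beta=\nu^\beta_{k,p}$ and $\rho=\rho_k$, and assume that $\nu^\beta(K^\beta)\geq c_k$ for all $\beta\leq\kappa$. Let $\alpha\leq\gamma\leq\kappa$, and let $Y,H\subseteq K^\alpha$ be clopen with
\[\nu^\alpha(Y)<u,\qquad \rho u\leq c_k,\qquad \nu^\alpha(H)>\varepsilon>0.\]
Then there is $x\in K^\alpha$ such that
\begin{enumerate}
\item $\nu^\delta(Y_{x\rest\delta})<\rho u$ for every $\delta\in[\alpha,\gamma]$, and
\item either $x\in H$ or $\nu^\gamma(Y_{x\rest\gamma})<\rho u-\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\cP\subseteq\K^\alpha_{k,p}$ covering $Y$ with $\|\cP\|<u$. Call $t\in\cP$ \emph{early} if $\en(t^2)\leq\gamma$. Put $\eta=\varepsilon/\rho$ and
\[e_\delta(x)=\sum\{w(t):t\text{ is early},\ \bg(t)\leq\delta,\ x\in C_t\},\qquad e=e_\gamma.\]
The function $e_\delta$ is locally constant, depends only on $x\rest\delta$, and increases with $\delta$. All early creatures begin below $\gamma$.

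\begin{claim}\label{cl}
There is $x\in K^\alpha$ such that $x\notin\forb(t^1)\cap\forb(t^2)$ for every early $t$, and either $x\in H$ or $e(x)>\eta$.
\end{claim}

\noindent\emph{Proof of the claim.} For each early $t$, take the piece $t^1$ and shrink its guard to $\{x\in C_t:e_{\bg(t)}(x)\leq\eta\}$. At any point $x$, the creatures $t$ whose shrunken guard contains $x$ have total weight at most $\eta$; to see this, consider the one that begins last. So the new family has price at most $\rho\eta=\varepsilon$, and some $y\in H$ is not covered by it. Thus
\begin{equation}\tag{$*$}
y\notin\forb(t^1)\quad\text{whenever $t$ is early and }e_{\bg(t)}(y)\leq\eta.
\end{equation}
If $e(y)\leq\eta$, let $x=y$.

Otherwise let $\tau\in[\alpha,\gamma]$ be least with $e_\tau(y)>\eta$, and put $s=y\rest\tau$. The creatures $(t^2)_s$, for early $t$ with $\bg(t^2)\geq\tau$, form a family of price less than $\rho u\leq c_k$. It cannot cover $K^\tau$. So some $x$ extending $s$ lies outside $\forb(t^2)$ for all these $t$.

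Any other early $t$ has $\en(t^1)\leq\tau$ by \ref{cut}(c). Then $\bg(t)<\tau$, so $y\notin\forb(t^1)$ by $(*)$. Since $\forb(t^1)$ is determined below $\tau$, also $x\notin\forb(t^1)$. Finally, $e(x)\geq e_\tau(x)=e_\tau(y)>\eta$. This proves the claim.

\medskip
Take $x$ as in the claim and let $\delta\in[\alpha,\gamma]$. If $t\in\cP$ and $\en(t^2)\leq\delta$, then $t$ is early and $\forb(t^1)\cap\forb(t^2)$ is determined below $\delta$. Hence no extension of $x\rest\delta$ belongs to $\forb(t)$. Every other $t\in\cP$ has $\bg(t^3)\geq\delta$. Therefore
\[\{(t^3)_{x\rest\delta}:t\in\cP,\ \en(t^2)>\delta\}\]
covers $Y_{x\rest\delta}$, and its price is at most $\rho\|\cP\|<\rho u$. This gives (1).

For $\delta=\gamma$ this family uses no early creature, and $e(z)=e(x)$ for all $z$ extending $x\rest\gamma$. So its price is at most $\rho(\|\cP\|-e(x))$. If $e(x)>\eta$, this is less than $\rho u-\varepsilon$, which gives (2).
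\end{proof}

\begin{theorem}\label{positive}
$\nu^\alpha_{k,p}(K^\alpha)\geq c_k$ for all $1\leq k\leq p$ and $\alpha\leq\kappa$.
\end{theorem}

\begin{proof}
We use downward induction on $k$. Let $k=p$, and consider a family of simple creatures of price $<1$. Choose $x(\xi)$ by recursion on $\xi$. The creatures that begin at $\xi$ and whose guards contain $x\rest\xi$ have total weight $<1=\varphi_\xi(K_\xi)$. So $x(\xi)$ can be chosen outside their sets, and the resulting point is not covered.

Now let $k<p$ and assume the statement for $k+1$. Write $\nu^\beta=\nu^\beta_{k+1,p}$, $\rho=\rho_{k+1}$, $\varepsilon=2^{-k}$ and $R=2^{k+2}$. Then $\varepsilon<c_{k+1}$ and
\[\rho^{2R}c_k=2^{2^{-k-1}}c_k\leq(1+2^{-k-1})c_k\leq c_{k+1}.\]
Let $\cP\subseteq\K^\alpha_{k,p}$ have price $<c_k$. We look for a point that it does not cover. Let $\cT$ be the family of its members of order $k$, and let $Y$ be the union of the sets $\forb(t)$ over its other members. Then $\nu^\alpha(Y)<c_k$, and each $t\in\cT$ has more than $R$ rounds.

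For a node $s$ of height $\beta$, say that $t\in\cT$ has \emph{started} at $s$ if $\bg(t)\leq\beta$ and $s\in C_t$. Say that $t$ is \emph{pending} at $s$ if, in addition, some extension of $s$ lies in $\forb(t)$. We construct an increasing sequence of nodes $s_i$, of heights $\beta_i$, and numbers $u_i$, such that
\begin{enumerate}
\item[$(\alpha)_i$] $\nu^{\beta_i}(Y_{s_i})<u_i\leq\rho^{2i}c_k$;
\item[$(\beta)_i$] each creature pending at $s_i$ has at most $i$ rounds that begin below $\beta_i$.
\end{enumerate}
Start with the empty node, $\beta_0=\alpha$ and $u_0=c_k$. Suppose that $s_i$ is given and $i<R$. Note that $\rho^2u_i\leq c_{k+1}$, so the uses of \ref{pass} below (with $k+1$ in place of $k$) are legitimate.

\smallskip
\emph{Case 1: some creature is pending at $s_i$.} By $(\beta)_i$, each pending creature has a round beginning at or above $\beta_i$. Call the first such round its \emph{next round}. Choose a pending $t$ whose next round $[m_j,m_{j+1})$ ends first, and put $\gamma=m_{j+1}$.

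Apply \ref{pass} on $[\beta_i,m_j]$, with $u=u_i$ and $H$ the whole space, to extend $s_i$ to a node $s'$ of height $m_j$. Apply it again on $[m_j,\gamma]$, with $u=\rho u_i$ and $H=K^{m_j}\setminus(X_j)_{s'}$, where $X_j$ is the set attached to this round of $t$. We get a node $s''\supseteq s'$ of height $\gamma$ such that
\begin{equation}\tag{$**$}
\nu^\delta(Y_{s''\rest\delta})<\rho^2u_i\quad\text{for all }\delta\in[\beta_i,\gamma].
\end{equation}
Moreover, as $X_j$ is determined below $\gamma$, either $t$ is not pending at $s''$ or $\nu^\gamma(Y_{s''})<\rho^2u_i-\varepsilon$.

\smallskip
\emph{Case 2: no creature is pending at $s_i$.} Put $\gamma=\kappa$ and apply \ref{pass} once, with $H$ the whole space. We get $s''\supseteq s_i$ of height $\kappa$ satisfying $(**)$.

\smallskip
In both cases, use the first of the following rules that applies.
\begin{enumerate}
\item[(i)] If some member of $\cT$ has started at $s''$ but not at $s_i$, let $s_{i+1}$ be the shortest initial segment of $s''$ at which such a creature has started. Put $u_{i+1}=\rho^2u_i$.
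\item[(ii)] If we are in Case 1 and $t$ is not pending at $s''$, put $s_{i+1}=s''$ and $u_{i+1}=\rho^2u_i$.
\item[(iii)] If we are in Case 1, put $s_{i+1}=s''$ and $u_{i+1}=\rho^2u_i-\varepsilon$.
\item[(iv)] If we are in Case 2, stop.
\end{enumerate}
After (i)--(iii), clause $(\alpha)_{i+1}$ holds. To check $(\beta)_{i+1}$, consider a creature pending at $s_{i+1}$. If it had not started at $s_i$, then by rule (i) it begins exactly at $\beta_{i+1}$. If it had, then it was pending at $s_i$, and its next round ends at or above $\gamma\geq\beta_{i+1}$. So at most one of its rounds begins in $[\beta_i,\beta_{i+1})$.

The creatures started at a given node have a common point in their guards, and each has weight at least $2^{-k}$. So there are fewer than $2^k$ of them. Hence each of the rules (i) and (ii) is used fewer than $2^k$ times. If (iii) is used $q$ times before stage $i\leq R$, then
\[0<u_i\leq\rho^{2i}c_k-q\varepsilon<1-q\varepsilon,\]
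so $q<2^k$. Since $3\cdot2^k<R$, rule (iv) is used at some stage $i<R$.

At that stage $s''$ is a point of $K^\alpha$. By $(**)$ we have $\nu^\kappa(Y_{s''})<1$, so $s''\notin Y$. Any $t\in\cT$ with $s''\in C_t$ had started at $s_i$ and was not pending there, so $s''\notin\forb(t)$. Thus $\cP$ does not cover $s''$.
\end{proof}

For clopen $a\subseteq K_\xi$ let $[a]_\xi=\{x\in K:x(\xi)\in a\}$.

\begin{proposition}\label{cylinder}
$\nu^0_{1,p}([a]_\xi)\geq\varphi_\xi(a)/4$.
\end{proposition}

\begin{proof}
Put $u=\varphi_\xi(a)/4$ and $\rho=\rho_1=2^{1/16}$, and suppose that $\nu^0_{1,p}([a]_\xi)<u$. Apply \ref{pass} with $\gamma=\xi$ and $H=K$. It gives a family $\cP\subseteq\K^\xi_{1,p}$ of price $<\rho u$ which covers $\{z\in K^\xi:z(\xi)\in a\}$.

The simple creatures in $\cP$ beginning at $\xi$ have guard $K^\xi$, so their total weight is less than $\varphi_\xi(a)$. Pick $v\in a$ outside their sets. Every other $t\in\cP$ has $\bg(t^3)\geq\xi+1$. The creatures $(t^3)_{\langle v\rangle}$ then cover $K^{\xi+1}$ at a price less than $\rho^2u<1/2$. This contradicts \ref{positive}.
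\end{proof}

\section{Getting exhaustivity}

We now remove the parameter $p$.

\begin{definition}
Fix a non-principal ultrafilter $U$ on $\omega$. Let $\nu^\alpha_k=\lim_{p\to U}\nu^\alpha_{k,p}$ and $\nu=\nu^0_1$. Let $\A_\beta$ be the algebra of clopen subsets of $K$ determined below $\beta$.
\end{definition}

These functions are submeasures, and $\nu^\alpha_k(K^\alpha)\geq c_k$.

\begin{proposition}\label{rules}\
\begin{enumerate}
\item Let $Y\subseteq K$ be clopen, and let $D_i\in\A_{\beta_i}$ $(i<n)$ be pairwise disjoint. Suppose that $\nu^{\beta_i}_k(Y_s)\leq\varepsilon$ for each $i<n$ and each node $s\in D_i$ of height $\beta_i$. Then $\nu(Y\cap\bigcup_{i<n}D_i)\leq\varepsilon$.
\item If $Y\in\A_{\xi+1}$ and $\varphi_\xi(\{v:s^\frown v\in Y\})\leq\varepsilon$ for all nodes $s$ of height $\xi$, then $\nu(Y)\leq\varepsilon$.
\item For each $k$ there is $N$ with the following property. Suppose that $m_0<\dots<m_N\leq\kappa$, $X_j\in\A_{m_{j+1}}$, and $\nu^{m_j}_{k+1}(K^{m_j}\setminus(X_j)_s)>2^{-k}$ for all $j<N$ and all nodes $s$ of height $m_j$. Then $\nu(\bigcap_{j<N}X_j)\leq2^{-k}$.
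\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume that $\varepsilon<1$. Let $\varepsilon<\varepsilon'<1$. Split each $D_i$ into finitely many sets $D\in\A_{\beta_i}$ on which the section $Y_s$ is constant. For $U$-almost all $p$, each of these finitely many sections has a cover from $\K^{\beta_i}_{k,p}$ of price $<\varepsilon'$. View its creatures as creatures over $0$, and intersect their guards with the corresponding $D$. All these creatures together cover $Y\cap\bigcup_iD_i$. Each point lies in at most one $D$, so the total price is still $<\varepsilon'$.

(2) Each section at height $\xi$ is covered by one simple creature of weight $\leq\varepsilon$. Apply (1).

(3) Take $N$ with $a_k\log_2(N/2^{k+2})\geq k$. Only finitely many sections are involved. So for $U$-almost all $p$ the given data, with guard $K$, form a creature of order $k$ and norm $k$.
\end{proof}

\begin{theorem}\label{exh}
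The submeasure $\nu$ is exhaustive.
\end{theorem}

\begin{proof}
We begin with two consequences of exhaustivity.

\begin{claim}\label{cauchy}
Assume that $\nu$ is exhaustive on $\A_\beta$.
\begin{enumerate}
\item If $L_n\in\A_\beta$ increase and $\eta>0$, then for all large $n$ we have $\nu(L_{n'}\setminus L_n)\leq\eta$ for every $n'\geq n$.
\item If $D_i\in\A_\beta$ and each point lies in only finitely many $D_i$, then $\nu(D_i)\to0$.
\end{enumerate}
\end{claim}

\noindent\emph{Proof of the claim.} If (1) failed, we would get infinitely many disjoint differences of submeasure $>\eta$. If (2) fails, we may pass to a subsequence and assume that $\nu(D_i)>\eta>0$ for all $i$. By (1), there are sets $F_n=D_n\cup\dots\cup D_{q_n}$ with $\nu(D_i\setminus F_n)\leq\eta2^{-n-1}$ for all $i\geq n$. Then $\nu(D_n\setminus\bigcap_{l\leq n}F_l)<\eta$, so $\bigcap_{l\leq n}F_l\neq\emptyset$. By compactness some point lies in every $F_n$, and hence in infinitely many $D_i$. This contradiction proves the claim.

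\medskip
We show by induction on $\beta\leq\kappa$ that $\nu$ is exhaustive on $\A_\beta$. The case $\beta=0$ is trivial. Let $\langle E_i:i<\omega\rangle$ be a disjoint sequence in $\A_\beta$, and fix $\varepsilon=2^{-k}$ with $k\geq1$.

Suppose that $\beta=\xi+1$. Let
\[D_i=\big\{x\in K:\varphi_\xi(\{v:(x\rest\xi)^\frown v\in E_i\})>\varepsilon\big\}\in\A_\xi.\]
As $\varphi_\xi$ is exhaustive, each point lies in only finitely many $D_i$. So $\nu(D_i)\to0$ by \ref{cauchy}(2). By \ref{rules}(2), $\nu(E_i\setminus D_i)\leq\varepsilon$. Hence $\limsup_i\nu(E_i)\leq\varepsilon$.

Suppose now that $\beta$ is a limit ordinal, so that $\A_\beta=\bigcup_{\alpha<\beta}\A_\alpha$. Take $N$ from \ref{rules}(3). We choose ordinals $m_0<\dots<m_N<\beta$ and integers $n_0<\dots<n_N$, starting with $m_0=n_0=0$. Given $m_j$ and $n_j$, put for $n>n_j$
\[F_{j,n}=\bigcup_{n_j\leq i<n}E_i,\qquad L_{j,n}=\big\{x\in K:\nu^{m_j}_{k+1}\big((F_{j,n})_{x\rest m_j}\big)>\varepsilon\big\}.\]
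The sets $L_{j,n}$ belong to $\A_{m_j}$ and increase with $n$. By the inductive hypothesis and \ref{cauchy}(1), choose $n_{j+1}>n_j$ so that, with $L_j=L_{j,n_{j+1}}$,
\[\nu(L_{j,n}\setminus L_j)\leq\varepsilon/N\quad\text{for all }n\geq n_{j+1}.\]
Put $F_j=F_{j,n_{j+1}}$, and choose $m_{j+1}\in(m_j,\beta)$ with $F_j\in\A_{m_{j+1}}$.

Let $X_j=L_j\setminus F_j$, and let $s$ be a node of height $m_j$. The complement of $(X_j)_s$ is $(F_j)_s$ if $s\in L_j$, and is the whole space otherwise. In both cases its $\nu^{m_j}_{k+1}$-submeasure exceeds $\varepsilon$. So $X=\bigcap_{j<N}X_j$ has $\nu(X)\leq\varepsilon$, by \ref{rules}(3).

Fix $i\geq n_N$ and put
\[L'_j=L_{j,i+1},\qquad D_j=\Big(\bigcap_{l<j}L'_l\Big)\setminus L'_j\qquad(j<N),\]
where the empty intersection is $K$. The sets $D_j\in\A_{m_j}$ are pairwise disjoint. Since $E_i\subseteq F_{j,i+1}$, we have $\nu^{m_j}_{k+1}((E_i)_s)\leq\varepsilon$ for all $s\in D_j$ of height $m_j$. Thus $\nu(E_i\cap\bigcup_jD_j)\leq\varepsilon$, by \ref{rules}(1).

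A point of $E_i\setminus\bigcup_jD_j$ lies in every $L'_j$ and in no $F_j$. So it belongs to $X$ or to some $L'_j\setminus L_j$. Altogether $\nu(E_i)\leq3\varepsilon$ for all $i\geq n_N$. As $k$ was arbitrary, the induction is complete.
\end{proof}

\begin{conclusion}\label{product}
Let $\langle K_\xi,\varphi_\xi:\xi<\kappa\rangle$ be any well-ordered sequence of compact zero-dimensional spaces with normalized exhaustive submeasures. There is an exhaustive submeasure $\nu$ on the clopen subsets of $K=\prod_{\xi<\kappa}K_\xi$, with $\nu(K)\geq1/2$, such that:
\begin{enumerate}
\item $\varphi_\xi(a)/4\leq\nu([a]_\xi)\leq\varphi_\xi(a)$ for every clopen $a\subseteq K_\xi$;
\item if $Y\in\A_{\xi+1}$ and $\varphi_\xi(\{v:s^\frown v\in Y\})\leq\varepsilon$ for all nodes $s$ of height $\xi$, then $\nu(Y)\leq\varepsilon$.
\end{enumerate}
\end{conclusion}

\begin{proof}
Combine \ref{positive}, \ref{cylinder}, \ref{rules}(2) and \ref{exh}.
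\end{proof}

\section{The models}

Let $\B$ be the Maharam algebra obtained from $\nu$ by \ref{completion}. Let $\B_\beta$ be the closure of $\A_\beta$ in $\B$; it is a complete subalgebra. In this section each $K_\xi$ is finite or equal to $2^\omega$. A generic filter then determines points $g_\xi\in K_\xi$, by $\bv{\dot g_\xi\in a}=[a]_\xi$. The next proposition shows that $\B$ behaves like an iteration.

\begin{proposition}\label{generic}
Let $\dot a$ be a $\B_\xi$-name for a clopen subset of $K_\xi$ with $\varphi_\xi(\dot a)\leq\varepsilon$. Then $\nu(\bv{\dot g_\xi\in\dot a})\leq\varepsilon$.
\end{proposition}

\begin{proof}
Take a countable maximal antichain of elements $b_i\in\B_\xi$ with $b_i\Vdash\dot a=d_i$. Then $\bv{\dot g_\xi\in\dot a}=\bigvee_i(b_i\wedge[d_i]_\xi)$. By continuity it suffices to bound the finite subjoins. Finitely many $b_i$ can be approximated arbitrarily well by pairwise disjoint sets $D_i\in\A_\xi$. For these, $\nu(\bigcup_i(D_i\cap[d_i]_\xi))\leq\varepsilon$ by \ref{product}(2).
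\end{proof}

\begin{example}\label{ex}
Let $\mu$ be regular uncountable and let $\lambda=\lambda^{\aleph_0}\geq\mu$. There is a Maharam algebra whose generic extension $W$ satisfies $\gc=\lambda$ and has an increasing sequence of intermediate models $\langle W_\alpha:\alpha<\mu\rangle$ such that:
\begin{enumerate}
\item every set of fewer than $\mu$ reals in $W$ is contained in some $W_\alpha$;
\item for each $\alpha<\mu$ there is a real $r_\alpha\in W$ random over $W_\alpha$;
\item for each $\alpha<\mu$ and each $h:\omega\to\omega\setminus\{0\}$ in $V$, there is a slalom $S_{\alpha,h}\in W$ such that for every $f\in\omega^\omega\cap W_\alpha$ and almost all $n$,
\[f(n)<h(n)\ \Rightarrow\ f(n)\in S_{\alpha,h}(n).\]
\end{enumerate}
\end{example}

\noindent\textsc{Construction.} We use two kinds of factors. A \emph{random factor} is $2^\omega$ with Lebesgue measure. For $m\geq1$ and $n<\omega$, the \emph{$(m,n)$-factor} is the finite set of all functions $\sigma:2^n\to m$, with the following submeasure. For $v<m$ let $M_v=\{\sigma:v\notin\rng(\sigma)\}$, and put
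\[\varphi(a)=\min\Big\{1,\ 2^{-n}\cdot\min\big\{|I|:I\subseteq m,\ a\subseteq\textstyle\bigcup_{v\in I}M_v\big\}\Big\},\]
where $\min\emptyset=\infty$. Any $2^n$ values can be given separate places in a single $\sigma$, so $\varphi$ is normalized. Also $\varphi(M_v)\leq2^{-n}$.

Let $\kappa$ be the ordinal product $\lambda\cdot\mu$, and note that $\lambda\geq\gc$. In each block $[\lambda\cdot\alpha,\lambda\cdot(\alpha+1))$ reserve pairwise distinct coordinates $\xi(\alpha,h,n)$, for $h$ as in (3) and $n<\omega$, leaving $\lambda$ coordinates unused. Place the $(h(n),n)$-factor at $\xi(\alpha,h,n)$, and random factors at all other coordinates. For a generic $G\subseteq\B$ let
\[W=V[G],\qquad W_\alpha=V[G\cap\B_{\lambda\cdot\alpha}].\]

Each element of $\B$ is a limit of a sequence of clopen sets, and $\kappa$ has cofinality $\mu>\omega$. So $\B=\bigcup_{\alpha<\mu}\B_{\lambda\cdot\alpha}$, and each real of $W$ lies in some $W_\alpha$. By the ccc, $\mu$ remains regular, and (1) follows.

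Let $\xi$ carry a random factor. Let $\dot O$ be a $\B_\xi$-name for an open set of measure $\leq\varepsilon$, written as an increasing union of clopen sets. By \ref{generic} and continuity, $\nu(\bv{\dot g_\xi\in\dot O})\leq\varepsilon$. So $g_\xi$ is random over $V[G\cap\B_\xi]$. This gives (2). It also shows that these $\lambda$ many reals are distinct. As $\B$ is ccc and $|\B|\leq\lambda^{\aleph_0}=\lambda$, we get $\gc=\lambda$ in $W$.

Finally let $S_{\alpha,h}(n)=\rng(g_{\xi(\alpha,h,n)})$. Let $\dot f$ be a $\B_{\lambda\cdot\alpha}$-name for a member of $\omega^\omega$. Apply \ref{generic} to the name which is $M_{\dot f(n)}$ if $\dot f(n)<h(n)$ and is empty otherwise. It shows that the implication in (3) fails at $n$ with a Boolean value of submeasure at most $2^{-n}$. Since $\nu$ is countably subadditive and strictly positive on $\B$, the Boolean value of infinitely many failures is $0$. \qed

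\medskip
It remains to compute the diagram. The way in which $\gb$ and $\gd$ combine with bounded slaloms goes back to Miller \cite{Mi81} and Pawlikowski \cite{Pa85}.

\begin{conclusion}\label{main}
Let $\mu$ be regular uncountable and let $\lambda=\lambda^{\aleph_0}\geq\mu$. Some ccc $\omega^\omega$-bounding forcing preserves $\gb$ and $\gd$ and forces $\gc=\lambda$ and
\begin{gather*}
\cov(\N)=\non(\N)=\mu,\\
\add(\N)=\add(\M)=\min\{\gb,\mu\},\qquad \cov(\M)=\min\{\gd,\mu\},\\
\non(\M)=\max\{\gb,\mu\},\qquad \cof(\M)=\cof(\N)=\max\{\gd,\mu\}.
\end{gather*}
\end{conclusion}

\begin{proof}
Use \ref{ex}. Each function in $\omega^\omega\cap W$ is dominated by one from $V$. So unbounded and dominating families of $V$ remain such. By the ccc, an infinite family of functions in $W$ is dominated, member by member, by a family in $V$ of no larger size. Hence $\gb$ and $\gd$ are preserved. From now on we work in $W$, and the functions $h$ take positive values.

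\begin{claim}
$\cov(\N)=\non(\N)=\mu$.
\end{claim}

\noindent\emph{Proof of the claim.} Fewer than $\mu$ Borel null sets are all coded in one $W_\alpha$, and they miss $r_\beta$ for every $\beta\geq\alpha$. So $\cov(\N)\geq\mu$, and $\{r_\alpha:\alpha<\mu\}$ is not null.

For the other inequalities, take disjoint sets $J_n\subseteq\omega$ of size $2n$. Identify $2^{J_n}$ with $h(n)=4^n$. The set
\[Z_\alpha=\{y\in2^\omega:y\rest J_n\in S_{\alpha,h}(n)\text{ for almost all }n\}\]
is null and contains $2^\omega\cap W_\alpha$. By \ref{ex}(1), the sets $Z_\alpha$ cover $2^\omega$, and each set of size $<\mu$ lies in one of them. This proves the claim.

\medskip
By the claim and the inequalities of the diagram, only the following four estimates are still needed. We use \ref{char} for each of them.

\smallskip
$\add(\N)\geq\min\{\gb,\mu\}$. A smaller family $F\subseteq\omega^\omega$ lies in some $W_\alpha$ and is eventually strictly dominated by some $h\in V$. Then $S_{\alpha,h}$ catches all of $F$.

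\smallskip
$\cof(\N)\leq\max\{\gd,\mu\}$. Let $h$ range over a dominating family in $V$ of size $\gd$, and let $\alpha$ range over $\mu$. Every function is caught by one of these slaloms $S_{\alpha,h}$.

\smallskip
For the last two estimates, partition $\omega$ into intervals $I_n$ of size $2^n$. Let $f^*(n)\in\omega$ be the code of $f\rest I_n$ in a fixed enumeration of $\omega^{I_n}$. Define $e_{\alpha,h}\in\omega^\omega$ so that, at the $j$-th point of $I_n$, it agrees with the function coded by the $j$-th element of $S_{\alpha,h}(n)$, if there is one. By \ref{ex}(3), if $f\in W_\alpha$ and $f^*(n)<h(n)$ for infinitely many $n$, then $e_{\alpha,h}$ agrees with $f$ infinitely often.

\smallskip
$\cov(\M)\geq\min\{\gd,\mu\}$. A smaller family $F$ lies in some $W_\alpha$, and $\{f^*:f\in F\}$ is not dominating. So some $h$ exceeds each $f^*$, $f\in F$, infinitely often. Increasing $h$, we may take it in $V$. Then $e_{\alpha,h}$ agrees infinitely often with each $f\in F$.

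\smallskip
$\non(\M)\leq\max\{\gb,\mu\}$. Let $h$ range over an unbounded family in $V$ of size $\gb$, and let $\alpha$ range over $\mu$. Every function agrees infinitely often with one of these $e_{\alpha,h}$.
\end{proof}

\begin{conclusion}\label{values}
Let $\theta_1\leq\theta_2$ and $\mu$ be regular uncountable cardinals. Some ccc extension satisfies
\[\gb=\theta_1,\qquad\gd=\theta_2,\qquad\cov(\N)=\non(\N)=\mu,\]
with the continuum arbitrarily large. In particular, both parts of Problem \ref{prob} have a positive answer.
\end{conclusion}

\begin{proof}
By Hechler's theorem \cite{He74}, some ccc forcing makes $\theta_1\times\theta_2$ embed cofinally into $(\omega^\omega,\leq^*)$, and so forces $\gb=\theta_1$ and $\gd=\theta_2$. Apply \ref{main} in that extension.
\end{proof}

\begin{remark}\
\begin{enumerate}
\item Taking $\mu<\theta_1$, respectively $\mu>\theta_2$, we get the consistency of
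\begin{gather*}
\aleph_1<\add(\N)=\cov(\N)=\non(\N)<\gb=\non(\M)<\gd=\cof(\N)<\gc,\\
\aleph_1<\add(\N)=\gb<\cov(\M)=\gd<\cov(\N)=\non(\N)=\cof(\N)<\gc.
\end{gather*}
\item By results of Pawlikowski and Krawczyk \cite[Theorem 1.1]{BRS96}, adding one random real preserves $\add(\N)$, $\cof(\N)$, $\gb$ and $\gd$. It does not decrease $\cov(\N)$ or $\cov(\M)$, does not increase $\non(\N)$ or $\non(\M)$, and forces $\gb\leq\cov(\N)$ and $\non(\N)\leq\gd$. So one random real over the model of \ref{main} gives
\[\cov(\M)=\non(\N)=\min\{\gd,\mu\},\qquad\cov(\N)=\non(\M)=\max\{\gb,\mu\}.\]
With $\gb=\gd<\mu$, this is another proof of Main Theorem A of \cite{Br23}.
\end{enumerate}
\end{remark}

\section{Making the rank large}

So far we have not needed the lower bound in \ref{product}(1). It shows that the product remembers its factors.

\begin{conclusion}\label{rank}\
\begin{enumerate}
\item For any set of Maharam algebras there is a Maharam algebra in which each of them embeds as a complete subalgebra.
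\item For every ordinal $\gamma$ there is a Maharam algebra of exhaustivity rank at least $\gamma$.
\end{enumerate}
\end{conclusion}

\begin{proof}
(1) Well order the set, normalize the submeasures, and apply \ref{product} to the Stone spaces. Each map $a\mapsto[a]_\xi$ is a bi-Lipschitz Boolean embedding into $\B$. A Maharam algebra is complete in its metric \cite[\S393]{Fr}. So the image is closed, and hence is a complete subalgebra.

(2) By induction on $\gamma$ we find a compact zero-dimensional space $L_\gamma$ with a normalized exhaustive submeasure $\psi_\gamma$ such that $\rk_1(\psi_\gamma)\geq\gamma$. For $\gamma=0$ take a singleton.

Let $\gamma>0$. For $\xi<\gamma$ let $K_\xi$ be $L_\xi$ with a new isolated point $*$. Put $\varphi_\xi(a)=1$ if $*\in a$, and $\varphi_\xi(a)=\psi_\xi(a)$ otherwise. This is a normalized exhaustive submeasure. The family $\{\{*\}\}$ has rank at least $\xi$, so $\rk_1(\varphi_\xi)\geq\xi+1$.

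Take $\nu$ from \ref{product} on $L_\gamma=\prod_{\xi<\gamma}K_\xi$, and let $\psi_\gamma=\min\{1,4\nu\}$. This submeasure is normalized and exhaustive. The embeddings $a\mapsto[a]_\xi$ preserve disjointness and satisfy $\psi_\gamma([a]_\xi)\geq\varphi_\xi(a)$. Hence
\[\rk_1(\psi_\gamma)\geq\sup_{\xi<\gamma}(\xi+1)=\gamma.\]
Passing to the completion does not lower the rank.
\end{proof}

\begin{remark}
For $\gamma=\omega$, the proof gives an exhaustive submeasure which is not uniformly exhaustive, so it includes Talagrand's solution of Maharam's problem. The method has a limitation: the index set is linear, and this ties $\cov(\N)$ to $\non(\N)$ in \ref{main}. We do not know whether these two cardinals can be given arbitrary distinct values below $\gb$ or above $\gd$. Our models also do not settle whether Cicho\'n's maximum is consistent with $\cov(\M)<\non(\M)$.
\end{remark}

\end{document}
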